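\documentclass[11pt]{article}
\usepackage{mathpazo}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{nosep,topsep=2pt,leftmargin=*}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\OPT}{\textsc{Opt}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\len}{\operatorname{len}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Nearly Tight Lower Bounds for Randomized Online Sorting and TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
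\maketitle

\begin{abstract}
In \emph{Online Sorting}, $n$ real numbers arrive one at a time, each is written permanently into a free cell of an array, and the cost is the total variation of the result. \emph{Online TSP} is the same problem for points of a metric space. Suppose the array has $\gamma n$ cells for a fixed $\gamma>1$. Then i.i.d.\ uniform numbers can be placed at constant expected cost. For arbitrary inputs, the best algorithms are deterministic and have competitive ratio $O(\log^2 n)$ if the range of the input is known and $O(\log^3 n)$ if it is not. For randomized algorithms, to our knowledge, no superconstant lower bound was known, and in the related list labeling problem randomization lowers the cost from $\log^2 n$ to $\log^{1+o(1)}n$.

We prove that randomization cannot improve either exponent. For every fixed $\gamma$, every randomized algorithm has competitive ratio at least $\log^{2-o(1)}n$ with known range and $\log^{3-o(1)}n$ with unknown range, against an oblivious adversary. This determines the randomized competitive ratios of Online Sorting and Online TSP in linear space up to a factor $\log^{o(1)}n$. The first bound holds for one explicit input distribution that the algorithm knows in advance.
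\end{abstract}

\section{Introduction}

An instance of \emph{Online Sorting} consists of $n$ real numbers, presented one at a time, and an empty array with $m\ge n$ cells. Each number must be written into a free cell before the next one is shown, and it is never moved. The cost is the sum of the absolute differences between consecutive occupied cells. The offline optimum $\OPT$ is the difference between the largest and the smallest number. In the \emph{known-range} version, the numbers lie in $[0,1]$ and include $0$ and $1$, so $\OPT=1$. In the \emph{unknown-range} version they are arbitrary. A randomized algorithm is $\rho$-competitive if its expected cost is at most $\rho\cdot\OPT$ on every fixed input. Aamand, Abrahamsen, Beretta and Kleist~\cite{AABK} introduced the problem and showed that the optimal deterministic ratio for $m=n$ is $\Theta(\sqrt n)$. Abrahamsen, Bercea, Beretta, Klausen and Kozma~\cite{ABBKK} extended the lower bound to randomized algorithms. Two ways around this bound have been studied since.

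\subparagraph*{Stochastic Inputs.} For i.i.d.\ uniform numbers and $m=n$, Kalavas, Platanos and Tolias~\cite{KPT} achieved cost $O(\log^2n)$ with high probability. Hu~\cite{Hu} proved nearly matching bounds around $\log n$ for the expected cost, and Hermansen~\cite{Her} attained $O(\log n)$. The authors of~\cite{KPT} asked how far the assumptions on the input can be weakened. Random arrival order turned out to be enough~\cite{PT,FK}. With $m=(1+\varepsilon)n$, the expected cost on i.i.d.\ uniform numbers drops to $O(1+\log(1/\varepsilon))$~\cite{Her}.

\subparagraph*{Larger Arrays and Online TSP.} With $m=(1+\varepsilon)n$, no assumption on the input is needed for a polylogarithmic ratio. Azar, Panigrahi and Vardi~\cite{APV25} gave a deterministic algorithm with ratio $O(\log^2n/\varepsilon)$ for known range; see also~\cite{NW}. In \emph{Online TSP}~\cite{ABBKK,Ber}, the elements are points of a metric space, differences are replaced by distances, and $\OPT$ is the length of a shortest Hamiltonian path. Here the best ratio is $O(\log^3n/\varepsilon)$~\cite{APV26}, or $O(\log^2n/\varepsilon)$ if $\OPT$ is given~\cite{AABKKT}. Unknown-range sorting is the special case of the line.

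These results leave a basic question. With a linear number of cells, randomness in the input can bring the cost down to a constant. Can the algorithm's own coins, or full knowledge of a more general input distribution, do something similar?

\subsection{Our Contributions}

We show that neither can lower the exponent of the logarithm. In both theorems, $\gamma\ge1$ is an arbitrary constant, $n$ is large enough in terms of $\gamma$, and the $O(\cdot)$ hides an absolute constant.

\begin{restatable}{theorem}{known}\label{thm:known}
There is an explicit distribution over known-range inputs of length $n$ on which every online algorithm with at most $\gamma n$ cells, randomized or not, has expected cost at least
\[
\log^2 n\,\big/\,2^{O(\gamma\sqrt{\log\log n})}.
\]
\end{restatable}

\begin{restatable}{theorem}{unknown}\label{thm:unknown}
Every randomized algorithm for unknown-range Online Sorting with at most $\gamma n$ cells has competitive ratio at least
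\[
\log^3 n\,\big/\,2^{O(\gamma\sqrt{\log\log n})}.
\]
\end{restatable}

Together with the algorithms of~\cite{APV25,APV26}, this gives the following.

\begin{corollary}\label{cor:main}
Fix $\gamma>1$. With $\lfloor\gamma n\rfloor$ cells, the optimal randomized competitive ratio is $\log^{2-o(1)}n$ for known-range Online Sorting. It is $\log^{3-o(1)}n$ for unknown-range Online Sorting, for Online TSP in $[0,1]^d$ for every $d\ge1$, and for Online TSP in general metric spaces.
\end{corollary}

Theorem~\ref{thm:known} also marks a limit of the stochastic model. Apart from padding, its input is spread uniformly over $[0,1]$ in expectation and is generated by a simple branching process. Correlation between arrivals is enough to make it almost as hard as the worst case. We do not determine the exact ratios: a factor $2^{O(\sqrt{\log\log n})}$ remains between the upper and lower bounds.

\subparagraph*{Closest Prior Work.} For fixed $\gamma>1$, the published superconstant lower bounds that we know of are $\Omega(\log n/\log\log n)$ and apply only to deterministic algorithms~\cite{AABK,APV26}. Their adversaries inspect the array, which an oblivious adversary cannot do. From~\cite{AABK} we take the idea that space is wasted when the input abandons values for which cells have been set aside.

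\subsection{Technical Overview}

\subparagraph*{A $\log^{2-o(1)}n$ Lower Bound for Known Range.}
We arrange subintervals of $[0,1]$ in a tree with polylogarithmic branching and depth $\Theta(\log n/\log\log n)$. A \emph{visit} to an interval visits each of its children a geometric number of times, with mean one. Every interval is visited $\lambda=\log^{1-o(1)}n$ times in expectation, but the visits come in bursts. Writing the elements in arrival order costs about $\lambda$ per level, and we show that no algorithm does much better.

The proof follows a single cell. A cheap algorithm keeps nearby values in nearby cells, so the first element written into a block of the array ties the whole block to an interval. A cell therefore descends the tree as smaller and smaller blocks around it receive their first elements. If a visit to its interval ends before the cell has descended further, the cell \emph{skips} to the next visit. Geometric repetitions are memoryless, so the outcome of a skip has an exact law that the algorithm cannot influence. In particular, after a skip at level $j$ there is no next visit with probability $1/(j+1)$. Since a constant fraction of the cells must be used, skips are rare over some long range of levels.

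Rare skips are expensive. Cells that do not skip can descend only to children that are being visited, and these make up half of the interval. So the total length of the value ranges of the blocks shrinks geometrically from level to level, unless the array doubles back, which the algorithm pays for. It remains to show that this length is large at many levels. This is the case if many cells are filled during the same visit that opened their block, because one visit spreads its elements thinly.

Here lies the main difficulty. A skip at level $j$ takes the cell out of its current level-$g$ visit with probability $1/(j-g+1)$. The harmonic series diverges, so even rare skips can do this for most $g$. We show that a $2^{-O(\sqrt{\log\log n})}$ fraction of the levels escapes, although the algorithm chooses adaptively when to skip.

\subparagraph*{Extension to Unknown Range.}
We run many epochs at geometrically growing scales, so that space set aside in one epoch is almost useless to the others. An epoch consists of a random number of hard instances of growing size. The algorithm cannot tell which instance is the last, so it must be economical with space in most of them. In an epoch that runs all $\Theta(\log n/\log\log n)$ instances, their costs add up. This mirrors the doubling scheme used by the algorithms for unknown range~\cite{APV25,APV26}.

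\subsection{Other Related Work}

\subparagraph*{List Labeling.} In list labeling, the array must stay sorted and the cost is the number of moves. With linear space, the optimal deterministic cost per insertion is $\Theta(\log^2n)$~\cite{IKR,BKS}. Against an oblivious adversary, randomization lowers it to $O(\log^{3/2}n)$~\cite{B22} and further to $\log n\cdot(\log\log n)^{O(1)}$~\cite{B24}. Our results show that Online Sorting behaves differently.

\subparagraph*{Random Coverings.} Lemma~\ref{lem:return} is a classical computation for branching processes with geometric offspring~\cite{AN}. Sets left uncovered by \emph{independent} random intervals with heavy-tailed lengths were studied by Mandelbrot~\cite{Man} and by Fitzsimmons, Fristedt and Shepp~\cite{FFS}. The weights in Lemma~\ref{lem:uncovered} are the usual martingale of that theory~\cite{Kah}. What we add is control over intervals that are placed adaptively.

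\section{General Lower Bound Framework}\label{sec:frame}

Fix $\gamma\ge1$ and let $n$ be large. Logarithms written $\log$ are binary. The \emph{variation} of a set of placed elements is the sum of the absolute differences between consecutive ones in array order. By the triangle inequality, the variations of sets lying in disjoint subarrays add up to at most the final cost.

\subsection{Instance Description}

\subparagraph*{Parameters.} Let $\beta$ be the least power of $4$ with $\beta\ge\log^8n$. With $C_1$ a large absolute constant, put
\[
b=\beta^2,\quad D=\Big\lfloor\frac{\log n}{10\log b}\Big\rfloor,\quad R=\lceil\log^2n\rceil,\quad V=\big\lceil C_1\gamma\sqrt{\ln D}\,\big\rceil,\quad W=e^{1+\sqrt{\ln D}}.
\]
Let $\lambda$ be the largest power of two that is at most $D/2^V$. Then $b^D\le n^{0.1}$, $D=\Theta(\log n/\log\log n)$ and $\lambda=D^{1-o(1)}$. Our target cost is
\begin{equation}\label{eq:L}
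L:=\frac{\lambda^2}{1000\,W}\ \ge\ \log^2n\,\big/\,2^{O(\gamma\sqrt{\log\log n})}.
\end{equation}
Let $Q$ and $\sigma$ be the least powers of two that are at least $n^{0.3}$ and $n^{0.7}$, respectively.

\subparagraph*{Nodes.} Levels are numbered from $\lambda$ to $D$. The \emph{level-$j$ nodes} are the half-open intervals of length $\ell_j=Q^{-1}b^{\lambda-j}$ that partition $[0,1)$. For $j<D$, each has $b$ children at level $j+1$.

\subparagraph*{Batches.} Let $N\in[n^{0.8},n]$ be a power of two and put $u_j=N\ell_j/\lambda$. Each $u_j$ is a power of two and is at least $\beta$. A \emph{batch of size $N$} is the random sequence defined as follows.
\begin{itemize}
\item A \emph{visit} to a level-$D$ node outputs $u_D$ copies of its midpoint.
\item A visit to a node at level $j<D$ treats its children from left to right. For each child it tosses a fair coin. As long as the coin shows heads, it visits the child and then tosses again.
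\item The batch treats the $Q$ nodes of level $\lambda$ in the same way, with a coin that shows heads with probability $\lambda/(\lambda+1)$.
\end{itemize}
Every node is visited $\lambda$ times in expectation. Hence a union of nodes of total length $x$ receives $Nx$ elements in expectation. The next lemma follows from Chernoff bounds, and its proof is in the Appendix.

\begin{lemma}\label{lem:regular}
With probability at least $1-n^{-10}$, the batch is \emph{regular}, which means the following.
\begin{enumerate}[label=(\alph*)]
\item It has between $0.8N$ and $1.2N$ elements.
\item Let $A$ be a visit to a node at level $j<D$, and let $H$ be an interval of length $x$ inside that node. The children visited during $A$ cover a length of at most $0.6(x+R\ell_{j+1})$ of $H$, and $A$ outputs at most $2(x+R\ell_{j+1})N/\lambda$ elements in $H$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:return}
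Consider the moment when a visit to a level-$j$ node $I$ ends, and condition on the past. For $\lambda\le g\le j$, the probability that $I$ is not visited again within the enclosing level-$g$ visit is $1/(j-g+1)$. The probability that $I$ is never visited again in the batch is $1/(j+1)$.
\end{lemma}

\begin{proof}
The number of visits to a child has generating function $f(z)=1/(2-z)$. Let $q_k$ be the probability that one visit to the node $k$ levels above $I$ does not reach $I$. Then $q_0=0$ and $q_{k+1}=f(q_k)$, so $q_k=k/(k+1)$.

Let $i>\lambda$. When the enclosing level-$i$ visit ends, the number of immediate repetitions of it again has generating function $f$. None of them reaches $I$ with probability $f(q_{j-i})=q_{j-i+1}$. Multiplying over $i=g+1,\dots,j$ gives $q_1q_2\cdots q_{j-g}=1/(j-g+1)$.

At level $\lambda$ the repetitions have generating function $1/(1+\lambda(1-z))$, whose value at $q_{j-\lambda}$ is $(j-\lambda+1)/(j+1)$. Multiplying by $1/(j-\lambda+1)$ gives the second claim.
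\end{proof}

\subparagraph*{Territory.} Extend the array by unusable cells until its length is a multiple of $\sigma$, and cut it into \emph{segments} of $\sigma$ cells. We allow the algorithm to process some other elements before the batch. These elements and the algorithm's coins must be independent of the coins of the batch. If the input reaches its full length during the batch, the rest of the batch is withheld.

The \emph{territory} $\cT$ of the batch is the union of the segments that are empty before the batch and receive one of its elements. Let $\cC$ be the sum, over these segments, of the variation of the batch's elements in the segment. Both theorems follow from the next proposition.

\begin{proposition}\label{prop:main}
Suppose that $\E|\cT|\le\gamma N$, and that in expectation at least $N/2$ elements of the batch are placed in $\cT$. Then $\E\,\cC\ge L$.
\end{proposition}

The rest of this section is its proof. From now on, ``element'' means an element of the batch. We assume $\E\,\cC\le D^2$, since otherwise we are done.

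\subsection{The Life of a Cell}

For $\lambda\le j\le D$, cut every segment of $\cT$ into \emph{level-$j$ blocks} of $u_j/\beta$ cells. This is possible because $u_j/\beta$ is a power of two and is at most $N/Q\le\sigma$. The blocks form a forest under inclusion. The \emph{span} of a block $B$ is the smallest interval containing its elements, and $\len(B)$ is its length (zero if $B$ is empty). The lengths of pairwise disjoint blocks add up to at most $\cC$.

\begin{definition}
A level-$j$ block is \emph{tame} if it is nonempty, its elements lie in a single level-$j$ node, and its parent block, if any, is tame. For a tame level-$j$ block $B$, let $A(B)$ be the level-$j$ visit that output its first element. A cell is \emph{tame} if it holds an element and its level-$D$ block is tame.
\end{definition}

\begin{lemma}\label{lem:tame}
The expected number of tame cells is at least $N/3$.
\end{lemma}

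\begin{proof}
Let $\delta=\beta^{-1/2}$. Suppose that an element lies in a cell of $\cT$ that is not tame. Then for some $j$, either its level-$j$ block has length more than $\delta\ell_j$, or the element is within $\delta\ell_j$ of an endpoint of its level-$j$ node.

For each $j$, at most $\cC/(\delta\ell_j)$ blocks are that long, and they hold at most $N\cC/(\lambda\sqrt\beta)$ elements. The expected number of elements of the second kind is at most $2\delta N$. Summing over the levels gives at most $DN(D^2+2)/\sqrt\beta=o(N)$ elements in expectation.
\end{proof}

\subparagraph*{Skips.} Fix a cell $c$ of $\cT$. For $\lambda\le j\le D$, let $e_j$ be the first element placed in its level-$j$ block, and let $I_j$ be the level-$j$ node containing $e_j$. Let $e_{D+1}$ be the element placed in $c$. These elements arrive in this order, although some may coincide or never arrive. The cell is \emph{at level $j$} from the arrival of $e_j$ until the arrival of $e_{j+1}$.

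\begin{definition}
Whenever a visit to $I_j$ ends while $c$ is at level $j$, the cell makes a \emph{skip at level $j$}. For $\lambda\le g\le j$, the skip \emph{covers} $g$ if $I_j$ is not visited again within the enclosing level-$g$ visit. The skip is \emph{fatal} if $I_j$ is never visited again. We stop recording skips as soon as some $e_{j+1}$ falls outside $I_j$.
\end{definition}

A skip at level $j$ covers an interval of levels ending at $j$, and a fatal skip covers all of $\lambda,\dots,j$. After a skip at level $j$, no further skip is recorded until $I_j$ is visited again. So the outcome of each skip is known before the next one occurs, and a fatal skip is the last. By Lemma~\ref{lem:return}, conditionally on the history at the time of a skip at level $j$,
\begin{equation}\label{eq:law}
\Prb[\text{it covers }g]=\frac1{j-g+1},\qquad \Prb[\text{it is fatal}]=\frac1{j+1}.
\end{equation}

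\begin{lemma}\label{lem:pure}
A tame cell $c$ makes no fatal skip. If none of its skips covers $g$, then its element was output by $A(B)$, where $B$ is its level-$g$ block.
\end{lemma}

\begin{proof}
For a tame cell, $e_{j+1}\in I_j$ for every $j$. So all skips are recorded, and $e_{j+1}$ arrives during a visit to $I_j$, which rules out a fatal skip. The element $e_g$ is output by $A(B)$. Suppose that $j\ge g$ and that $e_j$ is output by $A(B)$. The cell passes from the level-$j$ visit of $e_j$ to that of $e_{j+1}$ by a sequence of skips at level $j$. None of them covers $g$, so all these visits lie within $A(B)$. Hence $e_{j+1}$ is output by $A(B)$, and the claim follows by induction.
\end{proof}

\subparagraph*{A Range with Few Skips.} We now follow a random cell of the territory. Let $M=\E|\cT|$. For a cell $c$ and an event $F$, define $\Prb_*[\{c\}\times F]=\Prb[F\text{ and }c\in\cT]/M$. This is a probability measure. The event $c\in\cT$ is decided before the first skip of $c$, so \eqref{eq:law} also holds under $\Prb_*$.

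At most one skip is fatal. Writing $j$ for the level of a skip, we get $\E_*\sum_{\text{skips}}1/(j+1)\le1$. For $J\in\{\lambda,2\lambda,\dots,2^{V-1}\lambda\}$ put
\[
h_J(j)=\begin{cases}0&\text{if }j<J,\\ 1/J&\text{if }J\le j<4J,\\ J/j^2&\text{if }j\ge4J.\end{cases}
\]
Then $\sum_Jh_J(j)\le6.5/j\le7/(j+1)$. We can therefore fix one of these $V$ values of $J$ with
\begin{equation}\label{eq:J}
\E_*\sum_{\text{skips}}h_J(j)\le 7/V.
\end{equation}
Let $G=\{J,\dots,2J-1\}$, and note that $2J\le D$. Let $s$ be the number of skips at levels in $[J,4J)$. By \eqref{eq:J}, $\E_*s\le7J/V$.

\begin{definition}
The \emph{debt} of the cell is defined by $d_J=0$ and, for $g\in G$, by $d_{g+1}=d_g+9$ if the cell skips at level $g$ and $d_{g+1}=\max(0,d_g-1)$ otherwise. A level $g\in G$ is \emph{good} if $d_g=0$ and no skip covers $g$.
\end{definition}

At a level of positive debt, either the cell skips or its debt decreases. So at most $10s$ levels of $G$ have positive debt.

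\subsection{Probability of Staying Uncovered}

\begin{lemma}\label{lem:uncovered}
With $\Prb_*$-probability at least $1-1/(12\gamma)$, the cell makes a fatal skip or has at least $J/(2W)$ good levels.
\end{lemma}

\begin{proof}
Let $\theta=1/\sqrt{\ln D}$, and let $K$ be the least power of two with $K\ge e^{4\sqrt{\ln D}}$. Since $K=D^{o(1)}\le J$, the number $a=J/K$ is a power of two.

\medskip\noindent\textbf{Step 1: Weights.}
Give each $g\in G$ weight $1$, and go through the skips at levels in $[g,g+a]$ in order. Suppose that the $t$-th of them is at level $j$.
\begin{itemize}
\item If $t>\theta(j-g)$, we \emph{freeze} $g$: its weight never changes again.
\item Otherwise $j>g$. Unless $g$ is already frozen, we set its weight to $0$ if the skip covers $g$, and multiply it by $1+1/(j-g)$ if not.
\end{itemize}
By \eqref{eq:law}, each update preserves the conditional expectation of the weight. Let $X_g(x)$ be the weight after all skips at levels at most $g+x$, and let $X_g=X_g(a)$ be the final weight. Then $\E_*X_g(x)=1$.

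The $t$-th factor is at most $1+\theta/t$, and $t\le D$. Hence $X_g(x)\le\exp(\theta(1+\ln D))\le W$. Moreover,
\begin{equation}\label{eq:growth}
X_g(2y)\le e^5\,X_g(y/K)\qquad\text{for every }y\ge1.
\end{equation}
Indeed, an update with $y/K<j-g\le2y$ has $t\le2\theta y$ and a factor of at most $1+\min(K/y,\theta/t)$. The minima with $t\le\theta y/K$ add up to at most $\theta$. The others add up to at most $\theta(1+\ln2K)$. Finally, $\theta(2+\ln2K)\le5$.

\medskip\noindent\textbf{Step 2: The weights are evenly spread.}
A \emph{window} is a subset of $G$ of the form $\{qy,\dots,(q+1)y-1\}$, where $q$ is an integer and $y$ is a power of two. Two windows are nested or disjoint, and $G$ is itself a window. Put
\[
\Delta=\sum_{\text{windows }Y}\Big|\sum_{g\in Y}X_g(|Y|/K)-|Y|\,\Big|.
\]
Windows of size less than $K$ contribute nothing. Let $Y$ have size $y\ge K$. The variable $X_g(y/K)-1$ is a sum of martingale differences at skips with levels in $(g,g+y/K]$. So $X_g(y/K)$ and $X_{g'}(y/K)$ are uncorrelated when $|g-g'|\ge y/K$, and the inner sum has mean $y$ and variance at most $2y^2W^2/K$. Summing over all windows,
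\[
\E_*\Delta\le(1+\log J)\,J\,W\sqrt{2/K}=o(J).
\]
The term for $Y=G$ shows that $\sum_{g\in G}X_g\ge J-\Delta$.

\medskip\noindent\textbf{Step 3: Spoiled levels carry little weight.}
Call $g\in G$ \emph{spoiled} if (i) it is frozen, or (ii) it is covered by a non-fatal skip at a level greater than $g+a$, or (iii) $d_g>0$.

The debt $d_g$ is known before the weight of $g$ is first updated. So the expected total weight of type (iii) equals the expected number of such levels, which is at most $10\,\E_*s\le70J/V$.

To each $g$ of type (i) or (ii) we assign a window $Y_g\ni g$. If $g$ is frozen by a skip at level $j$, the size of $Y_g$ is the largest power of two that is at most $j-g+1$. Otherwise its size is $a$. In both cases $X_g=X_g(x)$ for all $x\ge2|Y_g|$. Let $U$ be the union of these windows. The maximal ones among them partition $U$. Applying \eqref{eq:growth} in each maximal window $Y$, with $y=|Y|$, gives
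\begin{equation}\label{eq:spoiled}
\sum_{g\text{ of type (i) or (ii)}}X_g\le e^5(|U|+\Delta).
\end{equation}

It remains to bound $|U|$. Let $g$ be frozen at level $j$, and put $y=|Y_g|$. The interval $Y_g\cup[g,j]$ lies in $[J,4J)$ and contains at most $3y$ levels. The number of skips at these levels is at least $\max(1,\theta(j-g))\ge\theta y/2$. Any finite family of intervals has a subfamily with the same union that contains each point at most twice. So the windows of type (i) contain at most $12s/\theta$ levels in total.

For type (ii), consider a skip at level $j\in[J,4J)$. List from right to left the windows of size $a$ that contain a level below $j-a$. There are at most $K$ of them. In the $i$-th one, every such level is at distance at least $\max(1,i-1)\,a$ from $j$. By \eqref{eq:law}, the skip adds at most $2+\ln K$ levels to $U$ in expectation. A skip at level $j\ge4J$ is non-fatal and covers a level of $G$ with probability
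\[
\frac1{j-2J+2}-\frac1{j+1}\le\frac{4J}{j^2},
\]
and it then adds at most $J$ levels. In both cases the skip adds at most $(4+\ln K)\,J\,h_J(j)$ levels in expectation. By \eqref{eq:J},
\[
\E_*|U|\le\Big(\frac{12}\theta+4+\ln K\Big)\frac{7J}V=O\Big(\frac{J\sqrt{\ln D}}V\Big).
\]

\medskip\noindent\textbf{Step 4: Conclusion.}
Let $\Lambda$ be $\Delta$ plus the total weight of the spoiled levels. By Steps 2 and 3, $\E_*\Lambda=O(J\sqrt{\ln D}/V)+o(J)$. This is at most $J/(24\gamma)$ if $C_1$ is large enough. By Markov's inequality, $\Lambda<J/2$ with probability at least $1-1/(12\gamma)$.

In that event the unspoiled levels have total weight at least $J-\Lambda>J/2$. So at least $J/(2W)$ of them have positive weight. Let $g$ be such a level. It has $d_g=0$. Since it is not frozen and its weight is positive, no skip at a level in $[g,g+a]$ covers it. No later non-fatal skip covers it either. Hence $g$ is good unless the cell makes a fatal skip.
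\end{proof}

Let $Z$ be the number of pairs $(c,g)$ such that $c$ is a tame cell and $g$ is a good level for $c$. By Lemma~\ref{lem:tame}, the random cell is tame with probability at least $N/(3M)$. Tame cells make no fatal skip, and $1/(12\gamma)\le N/(12M)$. So Lemma~\ref{lem:uncovered} gives
\begin{equation}\label{eq:Z}
\E Z\ge M\Big(\frac N{3M}-\frac N{12M}\Big)\frac J{2W}=\frac{NJ}{8W}.
\end{equation}

\subsection{Cost Analysis}

We now show that every good pair has to be paid for. For a block $B$ above level $D$, let $k_B(x)$ be the number of child blocks whose span contains $x$. The \emph{excess} of $B$ is
\[
\ex(B)=\int\max\big(0,k_B(x)-1\big)\,dx.
\]
For any set of children of $B$, the sum of their lengths is at most the length of the union of their spans plus $\ex(B)$.

\begin{lemma}\label{lem:excess}
The excesses of all blocks, over all levels, add up to at most $\cC$.
\end{lemma}

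\begin{proof}
Fix a number $x$ that is not an element. The blocks whose span contains $x$ form a forest, which has at least $\sum_B\max(0,k_B(x)-1)$ leaves. The leaves are disjoint blocks. Each contains two consecutive elements on opposite sides of $x$. The number of such pairs within the segments of $\cT$, integrated over $x$, equals $\cC$.
\end{proof}

\begin{lemma}\label{lem:cost}
Let $\xi=DR\lambda|\cT|/(N\beta)$. If the batch is regular, then $Z\le(2N/\lambda)(30\,\cC+11\xi)$.
\end{lemma}

\begin{proof}
There are $|\cT|\beta/u_j$ blocks at level $j$. So the sum of $R\ell_{j+1}$, over all $j\in G$ and all level-$j$ blocks, is at most $\xi$.

The cells of a tame block $B$ at level $j\in G$ make the same skips at all levels less than $j$. They therefore have the same debt $d_j$, and we put $\omega(B)=(3/4)^{d_j}\le1$. Define
\[
\Phi_j=\sum_{B\text{ tame, at level }j}\omega(B)\len(B).
\]
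Then $\Phi_J\le\cC$. Let $B$ be a tame block at level $j$, with $j,j+1\in G$. Its tame children are of two kinds.
\begin{itemize}
\item \textbf{Prompt children}, whose first element was output by $A(B)$. Their cells do not skip at level $j$, so their weight is at most $\min(1,\frac43\omega(B))$. The span of each lies in the span of $B$ and in a level-$(j+1)$ node visited during $A(B)$. By Lemma~\ref{lem:regular}(b), their lengths add up to at most $0.6(\len(B)+R\ell_{j+1})+\ex(B)$.
\item \textbf{Late children}, which are all the others. Their cells skip at level $j$, so their weight is $(3/4)^9\omega(B)\le\omega(B)/10$. Their lengths add up to at most $\len(B)+\ex(B)$.
\end{itemize}
So the children of $B$ contribute at most $0.9\,\omega(B)\len(B)+2\ex(B)+R\ell_{j+1}$ to $\Phi_{j+1}$. Every tame block at level $j+1$ has a tame parent. Summing over $B$ and $j$, and using Lemma~\ref{lem:excess}, we get
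\[
\sum_{j\in G}\Phi_j\le\cC+0.9\sum_{j\in G}\Phi_j+2\,\cC+\xi,
\qquad\text{that is,}\qquad \sum_{j\in G}\Phi_j\le30\,\cC+10\xi.
\]

Now let $(c,g)$ be a pair counted by $Z$, and let $B$ be the level-$g$ block of $c$. Then $B$ is tame and $\omega(B)=1$. By Lemma~\ref{lem:pure}, the element in $c$ was output by $A(B)$, and it lies in the span of $B$. By Lemma~\ref{lem:regular}(b), the block $B$ accounts for at most $2(\len(B)+R\ell_{g+1})N/\lambda$ such pairs. Hence $Z\le(2N/\lambda)(\sum_{g\in G}\Phi_g+\xi)$.
\end{proof}

\subparagraph*{Putting Everything Together.}
We have $\E\xi\le\gamma DR\lambda/\beta=o(1)$. Also $Z\le nD$ always, so irregular batches contribute $o(1)$ to $\E Z$. By \eqref{eq:Z} and Lemma~\ref{lem:cost},
\[
\frac{NJ}{8W}\le\frac{2N}\lambda\big(30\,\E\,\cC+o(1)\big).
\]
Since $J\ge\lambda$ and $\lambda^2/W\to\infty$, this gives $\E\,\cC\ge\lambda^2/(1000W)=L$. Proposition~\ref{prop:main} is proved. \qed

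\section{Online Sorting with Known Range}

\known*

\begin{proof}
Use the framework of Section~\ref{sec:frame} with $5\gamma$ in place of $\gamma$. Let $N$ be the largest power of two that is at most $n/2$. The input is one batch of size $N$, cut off after $n-2$ elements. It is followed by a $1$ and then by zeros until the length is $n$.

The territory has at most $\gamma n+\sigma\le5\gamma N$ cells. The array is empty at the start, so every placed element of the batch lies in the territory. A regular batch has at least $0.8N$ elements and is not cut off. So Proposition~\ref{prop:main} applies, and the expected cost is at least $\E\,\cC\ge L$. The bound follows from \eqref{eq:L}.
\end{proof}

\section{Unknown Range and Online TSP}

\unknown*

\begin{proof}
Let the algorithm be $\rho$-competitive. We may assume that $\rho\le\log^3n$. Use the framework of Section~\ref{sec:frame} with $32\gamma$ in place of $\gamma$.

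\medskip\noindent\textbf{Step 1: Epochs.}
Let $N_1$ be the least power of two that is at least $n^{0.8}$, and put $N_r=b^{r-1}N_1$ for $r=1,\dots,D$. \emph{Epoch $i$} plays independent batches of sizes $N_1,N_2,\dots$, each mapped affinely from $[0,1]$ onto $[2\cdot4^i,3\cdot4^i]$. After batch $r<D$ the epoch continues with probability $1/b$, and after batch $D$ it stops. So batch $r$ is played with probability $N_1/N_r$.

Call the sum of the sizes $N_r$ of the batches played the \emph{nominal size} of the epoch. It has mean $DN_1$ and is at most $2N_D\le4n^{0.9}$. Our first input consists of the epochs $1,\dots,k$, where $k=\lfloor n/(4DN_1)\rfloor\ge n/(8DN_1)$. Every input in this proof is cut off after $n$ elements, or padded to length $n$ with copies of the number $8$.

\medskip\noindent\textbf{Step 2: An epoch with small territories.}
Let $\cT_{i,r}$ be the territory of batch $r$ of epoch $i$. Let $t_{i,r}$ be the expectation of $|\cT_{i,r}|/N_r$, given that this batch is played. Territories of different batches are disjoint, so
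\[
N_1\sum_{i,r}t_{i,r}\le\gamma n+\sigma\le2\gamma n .
\]
Hence some epoch $i$ satisfies $\sum_rt_{i,r}\le16\gamma D$. We fix it. At least $D/2$ values of $r$ have $t_{i,r}\le32\gamma$.

Our second input consists of the epochs $1,\dots,i-1$ as before, followed by \emph{all} $D$ batches of epoch $i$. Up to the end of batch $r$ of epoch $i$, it has the same law as the first input conditioned on that batch being played. So on the second input, $\E|\cT_{i,r}|=t_{i,r}N_r$ for every $r$. Also $\OPT\le3\cdot4^i$, so the expected cost is at most $3\rho\cdot4^i$.

\medskip\noindent\textbf{Step 3: Batches land in their own territories.}
By a Chernoff bound, the first $i-1$ epochs have total nominal size at most $n/2$, except with probability $e^{-\Omega(n^{0.1})}$. By Lemma~\ref{lem:regular}, all batches are regular except with probability $n^{-9}$. Outside these exceptions nothing is cut off, and batch $r$ of epoch $i$ places at least $0.8N_r$ elements. Each of them that lies outside $\cT_{i,r}$ is of one of two kinds.
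\begin{itemize}
\item \textbf{It lies in $\cT_{i,r'}$ for some $r'<r$.} In expectation, these territories have at most $16\gamma D\,N_r/b=o(N_r)$ cells in total.
\item \textbf{It lies in a segment that holds an element of an earlier epoch.} Such a segment has variation at least $2\cdot4^i-3\cdot4^{i-1}\ge4^i$. So in expectation there are at most $3\rho$ of them, with at most $3\rho\sigma=o(N_r)$ cells in total.
\end{itemize}
Hence, in expectation, at least $N_r/2$ elements of the batch are placed in $\cT_{i,r}$.

\medskip\noindent\textbf{Step 4: Adding the costs.}
Proposition~\ref{prop:main} applies to every batch $r$ with $t_{i,r}\le32\gamma$. After rescaling, each of them causes expected variation at least $4^iL$ within the segments of its territory. The territories are disjoint, so $3\rho\cdot4^i\ge(D/2)\,4^iL$. Thus $\rho\ge DL/6$, and the theorem follows from \eqref{eq:L} and $D=\Theta(\log n/\log\log n)$.
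\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For fixed $\varepsilon>0$ and $(1+\varepsilon)n$ cells, \cite{APV25} gives a deterministic $O(\log^2n)$-competitive algorithm for known range, and \cite{APV26} gives a deterministic $O(\log^3n)$-competitive algorithm for every metric space. The lower bounds are Theorems~\ref{thm:known} and~\ref{thm:unknown}. Dividing the inputs of Theorem~\ref{thm:unknown} by $3\cdot4^k$ places them on an edge of $[0,1]^d$ and does not change the ratio.
\end{proof}

\section{Conclusion and Open Directions}

With linear space, the exponents $2$ and $3$ achieved by the known deterministic algorithms are optimal for randomized algorithms too. Knowing the input distribution does not lower the exponent $2$ once the arrivals may be correlated.

Two questions remain. The first is whether the factor $2^{O(\sqrt{\log\log n})}$ can be removed. It comes from balancing the rate of skips against the harmonic series in Lemma~\ref{lem:uncovered}. The second is the dependence on the size of the array. Our argument gives nothing once $\gamma$ is much larger than $\sqrt{\log\log n}$, so randomization may still help with $n\cdot\mathrm{polylog}(n)$ cells.

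\appendix
\section{Deferred Proofs}

\subsection{Proof of Lemma~\ref{lem:regular}}

\begin{proof}
We use the standard Chernoff bound for geometric variables. For $0<\eta<1$, a sum of $r$ independent geometric variables with common mean $\mu\ge1$ lies within a factor $1\pm\eta$ of $r\mu$, except with probability $2e^{-\Omega(\eta^2r)}$. Consider the following conditions.
\begin{enumerate}
\item The number of level-$\lambda$ visits is within a factor $1\pm1/(10D)$ of $Q\lambda$.
\item Each visit at a level less than $D$ makes a number of visits to its children that is within a factor $1\pm1/(10D)$ of $b$.
\item For each such visit and each run of $r\ge R$ consecutive children, at most $0.6r$ of these children are visited, and they receive at most $1.5r$ visits in total.
\end{enumerate}
The first condition fails with probability $e^{-\Omega(Q/D^2)}$. Given that a particular visit takes place, it violates the second or third condition with probability at most $e^{-\Omega(b/D^2)}+b^2e^{-\Omega(R)}$. For the number of visited children we use Hoeffding's inequality, as each child is visited with probability $1/2$. The expected number of visits is at most $2Q\lambda b^D\le n$. So all three conditions hold with probability at least $1-n^{-10}$.

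Assume that they hold. A product of at most $D$ factors of the form $1\pm1/(10D)$ lies in $[0.8,1.2]$. Hence each level-$j$ visit outputs at most $1.2u_j$ elements, and the batch has between $0.8N$ and $1.2N$ elements. This proves (a).

For (b), the interval $H$ meets at most $x/\ell_{j+1}+2$ children. So it is contained in a run of $r$ children with $R\le r\le x/\ell_{j+1}+R$. The visited children in this run have total length at most $0.6r\ell_{j+1}$. They receive at most $1.5r\cdot1.2u_{j+1}\le2r\ell_{j+1}N/\lambda$ elements from $A$. Both claims follow.
\end{proof}

\end{document}
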